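\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}
\newcommand{\tS}{\widetilde S}
\newcommand{\Drop}{{\sf Drop}}

\title{The diagonal time constant of the Eden model\\ has no $1/d$ expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First-passage percolation with exponential weights on $\Z^d$ is the continuous-time
version of the Eden growth model. Its time constant in the direction $(1,\ldots,1)$ is
known to converge when $d\to\infty$.

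We determine the three terms that follow the limit, with explicit constants. Their orders
are $1/d$, $1/d^2$ and $1/(d\log d)^2$. Hence, unlike the percolation threshold and the
connective constant, this time constant has no asymptotic expansion in powers of $1/d$.
The last term is a Brunet--Derrida correction: the lattice slows the growth as would a
limit of $d^{(1/2+o(1))d}$ on the size of a branching population.
\end{abstract}

\section{Introduction}

\subsection{The Eden model in high dimension}

Give the edges of $\Z^d$ independent exponential weights of mean $1$. The passage time
$T(\gamma)$ of a path is the sum of its weights, and $T(x,y)$ is the smallest passage time
of a path from $x$ to $y$. Almost surely (a.s.) it is attained by a unique path, the
\emph{geodesic}. The ball $B(t)=\{x:T(0,x)\le t\}$ is a Markov process. At each jump, a
uniform edge of its boundary is drawn and the outer end of this edge is added. This is the
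bond version of the Eden model.

By the shape theorem \cite{Ric,CD}, $B(t)/t$ converges a.s., for the Hausdorff distance,
to the unit ball of the norm $x\mapsto\lim T(0,nx)/n$. No formula is known for this norm
when $d\ge2$. We study its value at $\one=(1,\ldots,1)$, the \emph{diagonal time constant}
\[
\mu_d=\lim_{n\to\infty}T(0,n\one)/n .
\]
Let $\alpha=1.1996\ldots$ be the positive solution of $\alpha\tanh\alpha=1$. The
first-order behaviour of $\mu_d$ is known:

\begin{thm}[Martinsson \cite{Mar18}]\label{th:Mar}
When $d\to\infty$, $\mu_d\to\frac12\sqrt{\alpha^2-1}=0.3313\ldots$
\end{thm}

\subsection{Main result and ideas}

Once a lattice constant has been identified in the limit of high dimension, the next
question is whether it can be expanded in powers of $1/d$. The connective constant has
such an expansion to all orders (Hara \& Slade \cite{HS}), and so does the percolation
threshold (van der Hofstad \& Slade \cite{vdHS}). In the physics literature, $1/d$
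corrections were computed for Eden clusters by Parisi \& Zhang \cite{PZ} and for directed
polymers by Cook \& Derrida \cite{CoD}. We settle the question for $\mu_d$. Set
$\kappa=1/\cosh\alpha$.

\begin{thm}\label{th:main}
When $d\to\infty$,
\[
\mu_d=\frac{\sqrt{\alpha^2-1}}2\left(1+\frac{a_1}{2d}+\frac{a_2}{(2d)^2}
+\frac{2\pi^2\alpha^2+o(1)}{(d\log d)^2}\right),
\]
where $a_1=\kappa(1+\kappa)=0.857\ldots$ and
$a_2=\frac12\kappa^2(1+\kappa)(7+9\kappa-4\kappa^3)=2.676\ldots$
\end{thm}

\begin{cor}
There are no constants $c_0,c_1,c_2$ and $s>2$ such that
$\mu_d=c_0+c_1/d+c_2/d^2+O(d^{-s})$.
\end{cor}

The closest earlier result is Theorem~\ref{th:Mar}. Before it, Kesten \cite{Kes} had shown
that $\mu_d$ is of order $1$. The bound $\mu_d\ge\frac12\sqrt{\alpha^2-1}$ is due to Dhar
\cite{Dh86} and to Couronn\'e, Enriquez \& Gerin \cite{CEG}. Along an axis, the time
constant is equivalent to $\log d/(2d)$, see Dhar \cite{Dh88} and Auffinger \& Tang
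\cite{AT,AT2}. We do not use these results.

Here is an informal account of Theorem~\ref{th:main}. If different paths never led to the
same site, the growth would be a branching process. The line of descent of a fast particle
would be a Markov chain, and its lead $S_k$ over the front would be close to a centred
random walk. On the lattice, only one path to each site is a geodesic, and this removes
lines of descent in two ways.
\begin{itemize}
\item A line can be overtaken around a unit square. This has probability of order $d^{-2}$
at each step, and contributes to $a_2$.
\item During about $d^2$ steps, each coordinate fluctuates by about $\sqrt d$. Only about
$e^L$ sites are thus within reach, where $L=\frac d2\log d$. A line that falls back by $y$
has about $e^y$ competitors, so it cannot fall back by more than $L$. Keeping a random
walk in a strip of width $L$ has a cost of order $L^{-2}$ per step.
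\end{itemize}

A loss of order $(\log N)^{-2}$ for a front of $N$ particles was predicted by Brunet \&
Derrida \cite{BD97}, who also related it to mean-field polymers \cite{BD04}. It was proved
for branching with selection by B\'erard \& Gou\'er\'e \cite{BG}, and for the noisy KPP
equation by Mueller, Mytnik \& Quastel \cite{MMQ}. Our second moment argument in a strip
follows Gantert, Hu \& Shi \cite{GHS}, and the use of many simultaneous attempts follows
\cite{BG}. The comparison of first-passage percolation with a branching process is
classical (see Fill \& Pemantle \cite{FP}). The idea of counting the branches that no
competitor overtakes appears in Martinsson \cite{Mar16}.

\subsection{Comparison with the speed on the tree}

Call $h(x)=x_1+\cdots+x_d$ the \emph{height} of $x$, and let $M(t)$ be the largest height
in $B(t)$. The limit shape is convex and invariant under permutations of the coordinates,
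so $h$ attains its maximum over it on the diagonal. Therefore
\[
M(t)/t\to v:=d/\mu_d\qquad\text{a.s.}
\]
For $\theta>0$, let $\zeta=\zeta(\theta)$ be the larger solution of
\begin{equation}\label{eq:zeta}
\zeta+(2d-1)/\zeta=2d\cosh\theta .
\end{equation}
With $\varepsilon=1/(2d)$, the function $\varepsilon(\zeta-1)/\theta$ is analytic in
$(\theta,\varepsilon)$ near $(\alpha,0)$. It equals
$f_0+\varepsilon f_1+\varepsilon^2f_2+O(\varepsilon^3)$, where
\[
f_0=\frac{\cosh\theta}\theta,\qquad f_1=-\frac{1+1/\cosh\theta}{\theta},\qquad
f_2=\frac{\sinh^2\theta}{\theta\cosh^3\theta}.
\]
We have $f_0'(\alpha)=0$ and $f_0(\alpha)=f_0''(\alpha)=\sinh\alpha$. By the implicit
function theorem, $(\zeta-1)/\theta$ has a critical point $\theta=\alpha+O(1/d)$.
\emph{From now on $\theta$ is this point}, and
\[
\lambda=\zeta-1,\qquad v_0=\frac\lambda\theta,\qquad
\rho=\frac{\kappa^4+4\kappa^3+3\kappa^2}{(2d)^2},\qquad
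b=\frac{\pi^2\alpha^2}2,\qquad L=\frac d2\log d .
\]
One may think of $v_0$ as the speed of the growth on the tree of non-backtracking paths.

\begin{thm}\label{th:speed}
When $d\to\infty$, $\ v/v_0=1-\rho-(b+o(1))/L^2$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{th:main} from Theorem~\ref{th:speed}]
The critical value $\varepsilon v_0$ is
$f_0+\varepsilon f_1+\varepsilon^2\big(f_2-(f_1')^2/(2f_0'')\big)+O(\varepsilon^3)$, all
functions being evaluated at $\alpha$. Since $f_1'(\alpha)=(1+2\kappa)/\alpha^2$ and
$\alpha^{-2}=1-\kappa^2$,
\[
\frac{v_0}{2d\sinh\alpha}=1-a_1\varepsilon+r_2\varepsilon^2+O(\varepsilon^3),\qquad
r_2=\kappa^2(1-\kappa^2)\Big(1-\frac{(1+2\kappa)^2}2\Big).
\]
Hence $2\mu_d\sinh\alpha=1+a_1\varepsilon+(a_1^2-r_2)\varepsilon^2+\rho+(b+o(1))/L^2$.
It remains to note that $a_1^2-r_2+\kappa^4+4\kappa^3+3\kappa^2=a_2$ and
$1/\sinh\alpha=\sqrt{\alpha^2-1}$.
\end{proof}

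\subsection{Open problems}

We treat only the diagonal direction and exponential weights. We expect a similar
correction in other directions, for other weights, and for directed polymers at low
temperature. Our method does not give the order of the $o(1)$ in Theorem~\ref{th:main}.

\subsection{Plan of the paper and conventions}

Section~\ref{sec:chain} studies the Markov chain seen along a branch, and estimates the
probability that one or two branches are geodesics. The upper and lower bounds of
Theorem~\ref{th:speed} are proved in Sections~\ref{sec:up} and~\ref{sec:low}.

Throughout, $\eta\in(0,1/10)$ is fixed and $d$ is large. The positive constants $c,C$ may
depend on $\eta$, and all error terms are uniform over the paths considered. We set
$D=\lceil\log^5d\rceil$, and write $\tO(f)$ for a quantity bounded by $f$ times a fixed
power of $\log d$. We use two standard inequalities.
\begin{itemize}
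\item \emph{Harris} \cite{Har}: two events that are both increasing, or both decreasing,
in a family of independent variables are positively correlated.
\item \emph{Freedman} \cite{Fre}: let a martingale start from $0$ and have increments
bounded by $R$. The probability that its modulus reaches $x$ while the sum of its
conditional variances is at most $V$ is at most $2\exp(-x^2/(2V+2Rx))$.
\end{itemize}

\section{The Markov chain along a branch}\label{sec:chain}

\subsection{Definition of the chain}

A \emph{weighted path} is a lattice path $\gamma=(\gamma_0,\ldots,\gamma_n)$ with weights
$t_1,\ldots,t_n$ on its steps. We write $|\gamma|=n$, denote subpaths by $\gamma[i,j]$, and
set
\[
T_k=t_1+\cdots+t_k,\quad h_k=h(\gamma_k-\gamma_0),\quad S_k=\theta h_k-\lambda T_k,\quad
\Drop(\gamma)=\max_{i\le j}(S_i-S_j).
\]
Step $k$ is \emph{up} or \emph{down} according to the sign of $\xi_k=h_k-h_{k-1}$. Under
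$\P$, a self-avoiding path carries the weights of its edges.

Let $p=(d-1)e^\theta/(\zeta-e^\theta)$ and $q=(d-1)e^{-\theta}/(\zeta-e^{-\theta})$.
Equation~\eqref{eq:zeta} gives
\begin{equation}\label{eq:pq}
p+q=1,\qquad \frac p{d-q}=\frac{e^\theta}\zeta,\qquad \frac q{d-p}=\frac{e^{-\theta}}\zeta .
\end{equation}
Moreover $p>0.9$, $4pq=\kappa^2+O(1/d)$ and $\zeta=2d/\kappa+O(1)$.

\medskip\noindent{\bf The laws $\Q^0$ and $\Q$ --}
Start from $\gamma_0=0$. Give mass $p$ to each upper neighbour of $\gamma_k$, and mass $q$
to each lower neighbour. Under $\Q^0$, the site $\gamma_{k+1}$ is drawn proportionally to
its mass among the neighbours other than $\gamma_{k-1}$. The available mass $N_k$ is $d$
for $k=0$, $d-q$ after an up step, and $d-p$ after a down step.

Under $\Q$, the site $\gamma_{k-3}$ is excluded too. It is a neighbour of $\gamma_k$
exactly when step $k$ is opposite to step $k-2$; we then say that $k$ is a \emph{U-turn}.
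Let $u_k$ be the mass of $\gamma_{k-3}$ in this case, and $u_k=0$ otherwise.

Under both laws, the $t_k$ are exponential of rate $\zeta$, independent of each other and
of the steps. We denote the natural filtration by $(\mathcal F_k)$. The next lemma is a
version of the usual many-to-one formula (see \cite{Shi}).

\begin{lem}\label{lem:m21}
For every $\Phi\ge0$, summing over the self-avoiding paths from $0$,
\[
\E\sum_{|\gamma|=n}e^{S_n}\Phi(\gamma)=\E_\Q\big[J_n\Phi(\gamma);\ \gamma\text{ self-avoiding}\big],
\qquad J_n=\frac d{N_n}\prod_{k<n}\Big(1-\frac{u_k}{N_k}\Big)\le2 .
\]
\end{lem}

\begin{proof}
By \eqref{eq:pq}, a given self-avoiding path has $\Q$-probability
$e^{\theta h_n}\zeta^{-n}/J_n$. The law of its weights under $\Q$ has density
$\zeta^ne^{-\lambda T_n}$ with respect to their law under $\P$.
\end{proof}

Under $\Q^0$, $(\xi_k)$ is a two-state Markov chain with stationary mean
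$\bar\xi=d(p-q)/(d-2pq)$ and second eigenvalue $\chi=O(1/d)$. Differentiating
\eqref{eq:zeta} and using \eqref{eq:pq} gives $\zeta'/\zeta=\bar\xi$. Our choice of
$\theta$ thus means that
\begin{equation}\label{eq:crit}
\theta\bar\xi=\lambda/\zeta .
\end{equation}
In particular $\bar\xi\to1/\alpha>0.8$. Under $\Q$ we have, for $k\ge1$,
\begin{equation}\label{eq:drift}
\E_\Q[\xi_{k+1}-\bar\xi\mid\mathcal F_k]=\chi(\xi_k-\bar\xi)+O(u_k/d),
\end{equation}
and the left-hand side is $O(1/d)$ for every $k\ge0$.

\subsection{Auxiliary results on the chain}

The effect of the unit squares will be measured by
\[
K_0(\gamma)=\sum_{k=3}^n\frac{u_k}d,\qquad
K_1(\gamma)=\sum_{k\text{ U-turn}}(T_k-T_{k-3})+\sum_{k=2}^n\frac{(T_k-T_{k-2})^2}2
+\sum_{k=1}^n\frac{d\,t_k^3}3 .
\]
An index $k$ is \emph{marked} if step $k$ is along the same axis as one of the $D^3$
previous steps. It is \emph{doubly marked} if, in addition, one of the $D^3$ previous
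indices is marked. Under $\Q$, given $\mathcal F_{k-1}$, the index $k$ is marked with
probability at most $2D^3/d$.

\begin{df}
A non-backtracking weighted path with $n\le d^2D$ steps is {\bf typical} if, for all
$0\le i<j\le n$:
\begin{itemize}
\item[(a)] $|h_j-h_i-\bar\xi(j-i)|$ and $|\zeta(T_j-T_i)-(j-i)|$ are at most $D\sqrt{j-i}$;
\item[(b)] $\|\gamma_j-\gamma_i-(j-i)\bar\xi\,\one/d\|_\infty\le D\sqrt d$;
\item[(c)] at most $d^{1.1}$ indices are marked, and at most $d^{0.2}$ are doubly marked;
\item[(d)] $|(K_0+K_1)(\gamma[i,j])-\rho(j-i)|\le d^{-1/4}$.
\end{itemize}
\end{df}

Subpaths of a typical path are typical. By (a) and \eqref{eq:crit}, a typical path
satisfies
\begin{equation}\label{eq:typ}
t_k\le D/d,\qquad |S_j-S_i|\le3D\sqrt{j-i},\qquad
\|\gamma_j-\gamma_i\|_1\le8\ \Rightarrow\ j-i\le D^3 .
\end{equation}
By (d), $K_0$ and $K_1$ are $\tO(1)$. Hence $J_n=e^{-K_0+o(1)}$, and
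\begin{equation}\label{eq:JK}
J_n\,e^{-K_1(\gamma)}=e^{-\rho n+o(1)} .
\end{equation}

\begin{lem}\label{lem:typ}
For $n\le d^2D$, we have $\Q(\gamma[0,n]\text{ is not typical})\le\exp(-\log^4d)$.
\end{lem}

\begin{proof}
By a union bound, it is enough to show that each condition fails with probability at most
$e^{-cD}$, for given $i$, $j$ and a given coordinate.

(a) For $T$, this is the Chernoff bound for a Gamma variable. For $h$, the conditional
means of the increments add up to $\bar\xi(j-i)+O((j-i)/d)$, and
$(j-i)/d\le\sqrt{D(j-i)}$. Freedman's inequality concludes.

(b) A given coordinate moves with conditional probability at most $2/d$. Outside an event
of probability $e^{-cd}$, it moves at most $3dD$ times. The conditional mean of its
increment is $O(1/d)$, and it is $\bar\xi/d+O(d^{-2})$ unless this coordinate moved at one
of the last two steps. The accumulated error in the mean is thus $O(D)$. Apply Freedman's
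inequality with $V=2dD$.

(c) The conditional probabilities of being marked add up to $\tO(d)$. As long as at most
$d^{1.1}$ indices are marked, those of being doubly marked add up to $\tO(d^{0.1})$. Apply
Freedman's inequality twice.

(d) Let $c_k$ be the sum of the four terms of index $k$ in $K_0+K_1$, and condition on
$\mathcal F_{k-3}$. Each of the next three steps has at most two forbidden values. The
following estimates therefore hold up to a factor $1+O(1/d)$. The index $k$ is a U-turn
with probability $2pq/d=\kappa^2\varepsilon$, and then $u_k$ has mean $2pq$. Each weight
has mean $\kappa\varepsilon$. The four terms have respective means
\[
\kappa^4\varepsilon^2,\qquad 3\kappa^3\varepsilon^2,\qquad 3\kappa^2\varepsilon^2,\qquad
\kappa^3\varepsilon^2 .
\]
So $\E_\Q[c_k\mid\mathcal F_{k-3}]=\rho+O(d^{-3})$. This remains true if the weights are
truncated at $D/d$, which changes nothing when (a) holds. After truncation,
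$0\le c_k\le\tO(1/d)$, and the conditional variance of $c_k$ is $\tO(d^{-3})$. Freedman's
inequality, applied in each residue class of $k$ modulo $3$, gives
$|\sum_{k=i+3}^j(c_k-\rho)|\le d^{-1/3}$ outside an event of probability $\exp(-d^{1/4})$.
The remaining terms of $(K_0+K_1)(\gamma[i,j])$ are $\tO(d^{-2})$.
\end{proof}

\begin{lem}\label{lem:clt}
Let $r=r_d\to\infty$ with $r\le L$. Under $\Q$, for any $k=k_d$ and any conditioning on
$\mathcal F_k$, the process $\big((S_{k+\lfloor r^2u\rfloor}-S_k)/r\big)_{u\ge0}$ converges
in distribution to $\alpha W$, where $W$ is a standard Brownian motion.
\end{lem}

Since the sequences are arbitrary, the convergence is uniform over $r\in[\log d,L]$, over
$k$ and over the past.

\begin{proof}
By \eqref{eq:drift}, $(1-\chi)\sum_j(\xi_j-\bar\xi)$ is a martingale with bounded
increments, up to an error $O(1+\sum_ju_j/d)$. Over $O(r^2)$ steps, this error has mean
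$O(1+r^2/d^2)=o(r)$. The conditional variance of $\theta\xi_j-\lambda t_j$ tends uniformly
to $\alpha^2(1-\alpha^{-2})+1=\alpha^2$. The claim follows from \eqref{eq:crit} and the
martingale functional central limit theorem.
\end{proof}

We now show that a long branch is unlikely to end at a prescribed site. Let
\[
g_k=\sup_x\ e^{\theta h(x)}\zeta^{-k}\,\#\{\text{self-avoiding paths of $k$ steps from $0$ to $x$}\},
\qquad G(s)=\sum_{k\ge s}g_k .
\]

\begin{lem}\label{lem:hit}
$(i)$ For $1\le k\le d^{0.1}$, $g_k\le d^{-k/3}$.\\
$(ii)$ For $s\ge d^{0.05}$, $G(s)\le\exp(-c\min(s,d))$.\\
$(iii)$ For $s\ge d^2/D^4$, $G(s)\le\exp(-(1-o(1))L)$.
\end{lem}

\begin{proof}
A path of length $k=\|x\|_1+2y$ from $0$ to $x$ is made of $\|x\|_1$ prescribed steps and
$y$ pairs of opposite steps. Hence
\begin{equation}\label{eq:count}
\text{there are at most $k!\,d^y$ such paths.}
\end{equation}
As $e^\theta/\zeta\le2/d$, we get $g_k\le(2k/\sqrt d)^k$, which proves $(i)$.

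By \eqref{eq:pq}, $g_k\le2\sup_x\Q^0(\gamma_k=x)$. Cut the steps into consecutive triples.
Since $p>0.9$, outside an event of probability $e^{-ck}$, at least $j=\lceil k/6\rceil$
triples consist of three up steps. Given the signs, $\Q^0$ is uniform on non-backtracking
paths. So the axes of the middle steps of the first $j$ such triples are independent and
uniform, given all the other steps.

The largest atom of the multinomial law with $j$ balls and $d$ equally likely boxes is at
most $3\sqrt j\,\varphi(j/d)^d$, as one sees by conditioning $d$ independent Poisson
variables on their sum. Here $\varphi(a)\le\min(e^{-\min(a,1)},a^{-1/2})$ is the largest
atom of the Poisson law of mean $a$. Thus, for large $k$,
\[
g_k\le2e^{-ck}+6\sqrt k\,\min\Big(e^{-\min(k/6,\,d)},\ \big(k/(6d)\big)^{-d/2}\Big).
\]
Summing over $k\ge s$ gives $(ii)$ and $(iii)$.
\end{proof}

\subsection{Probability that a branch is a geodesic}

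\begin{prop}\label{prop:geo}
$(i)$ Take one self-avoiding path, or two vertex-disjoint self-avoiding paths and an edge
joining them. Fix the weights of all these edges so that the paths are typical. The
conditional probability that each path is a geodesic is at most
$\exp(-\sum K_1+o(1))$, where the sum is over the paths.\\
$(ii)$ For one typical self-avoiding path with $\Drop(\gamma)\le(1-\eta)L$, this
conditional probability is at least $\exp(-K_1(\gamma)-o(1))$.
\end{prop}

\begin{proof}
All probabilities in this proof are conditional on the fixed weights. A \emph{bypass} of
$\gamma$ is a self-avoiding path $\sigma$ from $\gamma_i$ to $\gamma_j$, with $i<j$, that
uses no edge of fixed weight. Let $E_\sigma=\{T(\sigma)<T_j-T_i\}$. These events are
decreasing, and none of them occurs if $\gamma$ is a geodesic. The bypass is \emph{square}
if $|\sigma|+j-i=4$.

\medskip\noindent{\bf Square bypasses --}
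By \eqref{eq:typ}, a square bypass satisfies
$\P(E_\sigma)=(1+\tO(1/d))(T_j-T_i)^{|\sigma|}/|\sigma|!$. Also by \eqref{eq:typ}, a ball
of radius $4$ contains $\tO(1)$ vertices of the paths. We count the square bypasses of
$\gamma$ according to their length.
\begin{itemize}
\item There is one of length $1$ for each U-turn.
\item There is one of length $2$ from $\gamma_{k-2}$ to $\gamma_k$, except possibly when
$k$ or $k+1$ is marked, or when the joining edge touches $\gamma_{k-2}$ or $\gamma_k$. The
exceptions contribute $\tO(d^{1.1-2})$ to $K_1$.
\item There are $2d-\tO(1)$ of length $3$ from $\gamma_{k-1}$ to $\gamma_k$. Indeed, each
of the $2d-2$ candidates is a bypass if its two inner vertices are off the paths.
\end{itemize}
Therefore
\begin{equation}\label{eq:sq}
\sum_{\sigma\text{ square bypass of }\gamma}\P(E_\sigma)=K_1(\gamma)+o(1).
\end{equation}

\noindent{\bf Proof of $(i)$ --}
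We use the proof of Janson's inequality by Boppana \& Spencer \cite{BS}. List the square
bypasses of the paths, and write $\sigma'\sim\sigma$ if $\sigma'$ precedes $\sigma$ and
shares an edge with it. Let $F$ be the event that $E_{\sigma'}$ fails for all earlier
$\sigma'$ that share no edge with $\sigma$. It is increasing and independent of
$E_\sigma$. By Harris' inequality,
\[
\P(E_\sigma\mid\text{no earlier event occurs})
\ge\P\Big(E_\sigma\setminus\bigcup_{\sigma'\sim\sigma}E_{\sigma'}\,\Big|\,F\Big)
\ge\P(E_\sigma)-\sum_{\sigma'\sim\sigma}\P(E_\sigma\cap E_{\sigma'}).
\]
Two edges lie in at most one common unit square. So each edge belongs to $\tO(1)$ square
bypasses. Of two distinct square bypasses, one has an edge that is not in the other, whence
$\P(E_\sigma\cap E_{\sigma'})\le(3D/d)(\P(E_\sigma)+\P(E_{\sigma'}))$. The sum of these
terms over all pairs $\sigma'\sim\sigma$ is thus $\tO(1/d)$. With \eqref{eq:sq}, this
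proves $(i)$.

\medskip\noindent{\bf Proof of $(ii)$ --}
If another path between the ends of $\gamma$ is faster, then one of its excursions away
from $\gamma$, suitably oriented, is a bypass for which $E_\sigma$ occurs. By Harris'
inequality, $\gamma$ is a geodesic with probability at least
$\prod_\sigma(1-\P(E_\sigma))$. The square bypasses contribute a factor $e^{-K_1+o(1)}$.
It remains to show that $\sum\P(E_\sigma)=o(1)$ over the other bypasses, which satisfy
$|\sigma|+j-i\ge6$.

Suppose first that $j-i\le d^{0.1}$, so that $T_j-T_i\le d^{-0.8}$. Write
\[
a=\|\gamma_j-\gamma_i\|_1\ge1,\qquad|\sigma|=a+2y,\qquad j-i=a+2z,\qquad\text{with }a+y+z\ge3 .
\]
By \eqref{eq:count}, given values of $i,j,y$ contribute at most $d^y(T_j-T_i)^{a+2y}$. The
pairs with $a\ge4$ thus contribute $\tO(d^{2.1-3.2})$ in total. If $a\le3$, then
$j-i\le D^3$ and $T_j-T_i=\tO(1/d)$, and at least $z$ indices in $(i,j]$ are marked. For
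$z=0$, $z=1$ and $z\ge2$, the numbers of such pairs are respectively $\tO(d^2)$,
$\tO(d^{1.1})$ and $\tO(d^{0.2})$. After summation over $y$, each pair contributes
respectively $\tO(d^{-3})$, $\tO(d^{-2})$ and $\tO(d^{-1})$. The total is $o(1)$.

Suppose now that $j-i>d^{0.1}$. Then $|\sigma|\ge h_j-h_i\ge(j-i)/2$. Markov's inequality
gives $\P(E_\sigma)\le e^{\lambda(T_j-T_i)}\zeta^{-|\sigma|}$, so the pair $(i,j)$
contributes at most
\[
e^{S_i-S_j}\,G\big((j-i)/2\big).
\]
If $j-i\le d^2/D^3$, then $|S_i-S_j|=o(\min(j-i,d))$ by \eqref{eq:typ}, and this is at most
$\exp(-cd^{0.1})$ by Lemma~\ref{lem:hit}$(ii)$. Otherwise it is at most $e^{-\eta L/2}$, by
Lemma~\ref{lem:hit}$(iii)$ and the assumption on $\Drop(\gamma)$. There are only
$\tO(d^4)$ pairs.
\end{proof}

\section{Proof of Theorem~\ref{th:speed} (upper bound)}\label{sec:up}

\subsection{Preliminary lemmas}

The exponential law has no memory. So, given the growth up to time $s$,
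\begin{equation}\label{eq:markov}
B(s+t)\text{ is distributed as }\bigcup_{x\in B(s)}\{y:T'(x,y)\le t\},
\end{equation}
where $T'$ is built from a new independent family of weights.

\begin{lem}\label{lem:growth}
Let $t>0$.\\
$(i)$ For $\theta'>0$, $\psi(t):=\E\sum_{x\in B(t)}e^{\theta'h(x)}\ge e^{\theta'vt}$.\\
$(ii)$ We have $v\ge\E M(t)/t$.\\
$(iii)$ The set $X_t=B(t)\cap\{h\ge0\}$ satisfies $\P(|X_t|\le N)\le Ne^{-dt/2}$ for
$N\le2^d$.
\end{lem}

\begin{proof}
$(i)$ By \eqref{eq:markov} and Jensen's inequality,
$\psi(t)^n\ge\psi(nt)\ge e^{\theta'\E M(nt)}$. Let $n\to\infty$ and use Fatou's lemma.

$(ii)$ Restart from a highest site at each multiple of $t$. By \eqref{eq:markov}, $M(nt)$
stochastically dominates a sum of $n$ independent copies of $M(t)$.

$(iii)$ Each line parallel to an axis that meets $X_t$ contains an edge going up from
$X_t$ to a site outside $B(t)$. By the Loomis--Whitney inequality, the product of the
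sizes of the $d$ projections of $X_t$ along the axes is at least $|X_t|^{d-1}$. So there
are at least $d|X_t|^{1-1/d}$ such lines. Until it exceeds $2^d$, $|X_t|$ thus dominates a
Yule process of rate $d/2$, whose size at time $t$ is geometric with parameter
$e^{-dt/2}$.
\end{proof}

\begin{lem}\label{lem:bm}
Let $R_u=\max_{s\le u}\alpha W_s$ and $Y_u=R_u-\alpha W_u$. For all $u\ge0$,
\[
\E\Big[e^{-\alpha W_u/\eta};\ \max_{s\le u}Y_s\le1+\eta\Big]\le Ce^{-bu/(1+3\eta)^2}.
\]
\end{lem}

\begin{proof}
Let $\nu=b/(1+3\eta)^2$ and $f(y)=\sin\frac{\pi(y+\eta)}{1+3\eta}$. Then $f\ge c$ on
$[0,1+\eta]$, $\frac{\alpha^2}2f''=-\nu f$, and $f'(0)\le f(0)/\eta$. Since $R$ increases
only when $Y=0$, It\^o's formula shows that $e^{\nu u-R_u/\eta}f(Y_u)$, stopped when $Y$
exceeds $1+\eta$, is a positive supermartingale. Finally $-\alpha W_u\le1+\eta-R_u$ on the
event considered.
\end{proof}

\subsection{Counting fast geodesics}

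Let $\delta=\rho+b/((1+4\eta)L)^2$. We prove that $v\le v_0(1-\delta)$ for large $d$, which
is the upper bound since $\eta$ is arbitrary. Suppose the contrary, and set
\[
\beta=\frac1{\eta L},\qquad\theta'=(1-\beta)\theta,\qquad
\lambda'=(1-\beta)(1-\delta)\lambda,\qquad\ell=AL^2,\qquad\tau=\ell/\lambda ,
\]
where the constant $A=A(\eta)$ is chosen below. For a path with $n$ steps,
\[
\theta'h_n-\lambda'T_n=S_n+V_n,\qquad\text{where }V_n=-\beta S_n+(1-\beta)\delta\lambda T_n .
\]
We have $\theta'v>\lambda'$, so $e^{-\lambda't}\psi(t)\ge1$ by Lemma~\ref{lem:growth}$(i)$.
Integrate over $t\in[\tau,2\tau]$, and index the sites by their geodesics from $0$. This
gives
\begin{equation}\label{eq:int}
\ell\le2\sum_{n\ge0}\E\sum_{\substack{\gamma\text{ geodesic}\\|\gamma|=n}}
e^{S_n+V_n}\,e^{-\lambda'(\tau-T_n)_+}\,1_{\{T_n\le2\tau\}} .
\end{equation}
On $\{T_n\le2\tau\}$ we have $V_n\le2\beta n+4\beta\ell$. By Lemma~\ref{lem:m21}, the term
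of index $n$ is at most
\[
2e^{2\beta n+4\beta\ell}\,\E_\Q\big[e^{-\lambda'(\tau-T_n)_+};\,T_n\le2\tau\big].
\]
Under $\Q$, $\zeta T_n$ is a sum of $n$ standard exponential variables, and $\beta\to0$. So
this term is at most $e^{-c\max(n,\ell)}$ when $n\notin[\ell/2,3\ell]$. To contradict
\eqref{eq:int}, it is therefore enough to prove that
\[
Z_n:=\E\sum_{\gamma\text{ geodesic},\ |\gamma|=n}e^{S_n+V_n}\le\frac1{10}
\qquad\text{for all }n\in[\ell/2,3\ell].
\]
We split $Z_n$ into three parts.

\medskip\noindent{\bf Paths that are not typical --}
Under $\Q$, the increments of $S$ have conditional mean $O(1/d)$. Hence
$\E_\Q e^{2V_n}\le\exp(Cn(\beta/d+\beta^2+\delta))\le\exp(C\log^2d)$. By
Lemmas~\ref{lem:m21} and~\ref{lem:typ} and the Cauchy--Schwarz inequality, these paths
contribute $o(1)$.

\medskip\noindent{\bf Typical paths with $\Drop(\gamma)>(1+\eta)L$ --}
Here $|V_n|=O(D)$. Fix $i<j$, and consider the geodesics with $S_j-S_i<-(1+\eta)L$. By
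uniqueness of geodesics, such a path is determined by $\gamma[0,i]$ and $\gamma[j,n]$.
These two pieces have no common edge, so their weights are independent. Given $\gamma_i$,
condition (b) leaves at most $(2D\sqrt d+1)^d=e^{(1+o(1))L}$ choices for $\gamma_j$. Apply
Lemma~\ref{lem:m21} with $\Phi=1$ to each piece, and sum over $i$ and $j$. The contribution
is at most
\[
4n^2\,e^{O(D)}\,e^{(1+o(1))L}\,e^{-(1+\eta)L}=o(1).
\]

\noindent{\bf Typical paths with $\Drop(\gamma)\le(1+\eta)L$ --}
Here $V_n=-\beta S_n+\delta n+o(1)$ by (a). By Proposition~\ref{prop:geo}$(i)$,
Lemma~\ref{lem:m21} and \eqref{eq:JK}, the contribution is at most
\[
e^{(\delta-\rho)n+o(1)}\ \E_\Q\big[e^{-S_n/(\eta L)};\ \Drop(\gamma[0,n])\le(1+\eta)L\big].
\]
The integrand is a bounded upper semicontinuous functional of $S/L$. Along any sequence
with $n/L^2\to u\in[A/2,3A]$, Lemmas~\ref{lem:clt} and~\ref{lem:bm} bound the upper limit
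by
\[
C\exp\Big(\frac{bu}{(1+4\eta)^2}-\frac{bu}{(1+3\eta)^2}\Big),
\]
where $C$ does not depend on $A$. For $A$ large enough, this is less than $1/20$. The upper
bound follows.\qed

\section{Proof of Theorem~\ref{th:speed} (lower bound)}\label{sec:low}

In this section we set
\[
b'=\frac b{(1-3\eta)^2},\qquad\delta=\rho+\frac{b'}{L^2},\qquad\tS_k=S_k+\delta k,
\]
\[
w=(1-2\eta)L,\qquad w_k=\min(w,\,8\sqrt k+8\log d).
\]
Since $\delta L\to0$, Lemma~\ref{lem:clt} also holds for $\tS$. Given $m$, we call a
self-avoiding weighted path with $m$ steps \emph{fast} if
\[
\tS_k\ge-w_k\ \text{ for all }k\le m,\qquad\text{and}\qquad\tS_m\ge-6\log d .
\]
We call it \emph{good} if it is fast and typical, and $\tS_k\le2\log d$ for all $k\le m$.

\subsection{The chain in a strip}

\begin{lem}\label{lem:strip}
There is an integer $m=(1+o(1))L^2\log^3d$ such that:\\
$(i)$ for $n\le m$ and any interval $I$ of length $(1-\eta)L$,
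$\ \Q(\tS_k\in I\text{ for all }k\le n)\le Ce^{-bn/L^2}$;\\
$(ii)$ $\Q(\gamma[0,m]\text{ is good})\ge e^{-b'm/L^2}$.
\end{lem}

\begin{proof}
Recall that $\alpha W$ stays in a fixed interval of length $x$ up to time $A\ge1$ with
probability at most $Ce^{-bA/x^2}$. Started in a compact subset of the interior, it stays
in the interior and ends in a given open subinterval with probability at least
$ce^{-bA/x^2}$.

$(i)$ Take $A$ large. By Lemma~\ref{lem:clt}, given the past, $\tS$ stays in $I$ during the
next $\lfloor AL^2\rfloor$ steps with probability at most $e^{-bA}$. Iterate this bound.

$(ii)$ Let $s_j=2^{-j}w/8$ and $I_j=[-3s_j,-2s_j]$, and let $j_*$ be the last index with
$s_{j_*}\ge\log d$. Fix $b''$ with $b/(1-2\eta)^2<b''<b'$. We ask $\tS$ to go through the
following stages, and let $m$ be their total length.
\begin{itemize}
\item Go from $0$ to $I_{j_*}$ in $\lceil s_{j_*}^2\rceil$ steps, within
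$[-4s_{j_*},s_{j_*}]$.
\item For $j=j_*-1,\ldots,0$, go from $I_{j+1}$ to $I_j$ in $\lceil s_j^2\rceil$ steps,
within $[-4s_j,0]$.
\item Go from $I_0$ to $I_0$ in $\lceil AL^2\rceil$ steps, within $[-w,0]$. Do this
$\lceil A^{-1}\log^3d\rceil$ times.
\item For $j=0,\ldots,j_*-1$, go from $I_j$ to $I_{j+1}$ in $\lceil s_j^2\rceil$ steps,
within $[-4s_j,0]$.
\end{itemize}
These stages imply all the inequalities required of $\tS$. By Lemma~\ref{lem:clt}, if $A$
is large, each stage of the third kind has conditional probability at least $2e^{-b''A}$.
Each of the other $O(\log d)$ stages has conditional probability at least $c$.

We also ask that no loop of length at most $D^3$ be closed during a stage. Given the past,
this fails with probability $o(1)$. Indeed, each of the first $D^3$ steps of the stage
closes such a loop with probability $\tO(1/d)$. A loop closed later lies within the stage.
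It has length at least $6$, so it contains three marked indices. This has probability
$\tO(d^{-3})$ at each of the $\tO(d^2)$ possible positions.

All the requirements are therefore met with probability at least
$d^{-C}e^{-b''\log^3d}\ge2e^{-b'm/L^2}$. By Lemma~\ref{lem:typ}, asking the path to be
typical removes at most half of this probability. A typical path has no loop longer than
$D^3$, by \eqref{eq:typ}, so the path is then self-avoiding.
\end{proof}

We fix this $m$, and set $\Lambda=3(b'-b)m/L^2$. It is of order $\eta\log^3d$.

\subsection{Fast paths from one site}

\begin{prop}\label{prop:one}
There is an integer $H$ with $|H-\bar\xi m|\le D\sqrt m$ such that, with probability at
least $e^{-\Lambda}$, some fast path from $0$ has $h_m=H$.
\end{prop}

\begin{proof}
Let $Z$ be the number of good paths from $0$ that are geodesics. A good path satisfies
$\Drop(\gamma)\le w+2\log d+\delta m\le(1-\eta)L$. By Proposition~\ref{prop:geo}$(ii)$,
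Lemma~\ref{lem:m21}, \eqref{eq:JK} and Lemma~\ref{lem:strip}$(ii)$,
\[
\E Z\ge\E_\Q\big[e^{-\tS_m+b'm/L^2-o(1)};\ \gamma[0,m]\text{ good}\big]\ge d^{-2}/2 .
\]
Next, fix $n\le m$ and an interval $I$ of length $(1-\eta)L$. Consider the typical
self-avoiding paths with $n$ steps from a given site, along which $\tS$ stays in $I$ and
$\tS_n\ge-8\log d$. Summing over these paths, Lemma~\ref{lem:m21}, \eqref{eq:JK} and
Lemma~\ref{lem:strip}$(i)$ give
\begin{equation}\label{eq:cont}
\E\sum_\gamma e^{-K_1(\gamma)}\le Cd^8e^{(b'-b)n/L^2}\le Cd^8e^{\Lambda/3}.
\end{equation}
In particular $\E Z\le Cd^8e^{\Lambda/3}$, by Proposition~\ref{prop:geo}$(i)$.

Let $\gamma\ne\gamma'$ be two paths counted by $Z$. By uniqueness of geodesics, they agree
up to some index $k<m$, and $\gamma''=\gamma'[k+1,m]$ is vertex-disjoint from $\gamma$.
Given $\gamma$, there are at most $2dm$ choices for $k$ and the joining edge
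$\{\gamma_k,\gamma'_{k+1}\}$. Given also the weights of $\gamma$ and of this edge,
$\gamma''$ is one of the paths of \eqref{eq:cont}, for an interval $I$ determined by these
data. Apply Proposition~\ref{prop:geo}$(i)$ to $\gamma$ and $\gamma''$, then
\eqref{eq:cont} to $\gamma''$, and finally \eqref{eq:cont} to $\gamma$. We get
\[
\E Z^2\le\E Z+Cdm\,(d^8e^{\Lambda/3})^2 .
\]
Hence $\P(Z>0)\ge(\E Z)^2/\E Z^2\ge d^{-C}e^{-2\Lambda/3}$. A good path has
$|h_m-\bar\xi m|\le D\sqrt m$, which leaves $\tO(d)$ possible values for $h_m$. Since
$\Lambda/\log d\to\infty$, one of them has the required property.
\end{proof}

\subsection{Fast paths from many sites}

Let $A_x$ be the event that some fast path from $x$ has $h_m=H$.

\begin{lem}\label{lem:many}
If $X\subset\Z^d$ is finite and $|X|\ge e^{11\Lambda}$, then
$\P\big(\bigcup_{x\in X}A_x\big)\ge1-2e^{-\Lambda}$.
\end{lem}

\begin{proof}
Let $r=\lceil8\Lambda/\log d\rceil$, and fix $x,y\in X$. List the self-avoiding paths from
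$x$ with $m$ steps and $h_m=H$. Let $A_{x,\gamma}$ be the event that $\gamma$ is the first
fast path of the list. These events form a partition of $A_x$.

If $A_y$ occurs, then so does the event $F_{y,\gamma}$ that one of the following holds:
\begin{itemize}
\item some fast path from $y$ with $h_m=H$ is vertex-disjoint from $\gamma$;
\item for some $k\le m$, a self-avoiding path of $k$ steps from $y$ meets $\gamma$ exactly
at its last vertex, and has $\tS_k\ge-w_k$.
\end{itemize}
The event $F_{y,\gamma}$ is decreasing and depends only on the weights off $\gamma$. Given
the weights on $\gamma$, the event $A_{x,\gamma}$ is increasing in the other weights.
Harris' inequality thus gives
\[
\P(A_{x,\gamma}\cap A_y)\le\P(A_{x,\gamma})\,\P(F_{y,\gamma}).
\]
The first alternative has probability at most $\P(A_0)$. If $y$ is at distance at least $r$
from $\gamma$, then by Markov's inequality the second has probability at most
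\[
(m+1)\sum_{k=r}^me^{w_k+\delta k}g_k\le d^{-r/4}\le e^{-2\Lambda}.
\]
Here we used the three parts of Lemma~\ref{lem:hit}, for $k\le d^{0.1}$, for
$d^{0.1}<k\le d^2/D^3$ and for $k>d^2/D^3$ respectively.

At most $(m+1)(2d+1)^r\le e^{9\Lambda}$ sites are within distance $r$ of $\gamma$. Summing
over $\gamma$, $y$ and $x$, we obtain
\[
\operatorname{Var}\Big(\sum_{x\in X}1_{A_x}\Big)\le|X|\,\P(A_0)\big(|X|e^{-2\Lambda}+e^{9\Lambda}\big).
\]
Chebyshev's inequality and Proposition~\ref{prop:one} conclude the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:speed}]
A fast path with $h_m=H$ has passage time at most
$\tau_1=(\theta H+\delta m+6\log d)/\lambda$. Let $\tau_0=24\Lambda/d$. By
Lemma~\ref{lem:growth}$(iii)$, $|X_{\tau_0}|\ge e^{11\Lambda}$ with probability at least
$1-e^{-\Lambda}$. By \eqref{eq:markov} and Lemma~\ref{lem:many}, $M(\tau_0+\tau_1)\ge H$
with probability at least $1-3e^{-\Lambda}$. Since $M\ge0$, Lemma~\ref{lem:growth}$(ii)$
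gives
\[
\frac v{v_0}\ge\frac{(1-3e^{-\Lambda})\,\theta H}{\theta H+\delta m+6\log d+\lambda\tau_0}.
\]
By \eqref{eq:crit}, $\theta H=m(1+\tO(1/d))$. Moreover $e^{-\Lambda}$ and $(\log d)/m$ are
$o(L^{-2})$, and $\lambda\tau_0\le96\Lambda$. Therefore
\[
\frac v{v_0}\ge1-\rho-\frac{b'+288(b'-b)+o(1)}{L^2}.
\]
As $b'\to b$ when $\eta\to0$, this is the required lower bound.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{AT} A.~Auffinger and S.~Tang, \emph{On the time constant of high dimensional first passage percolation}, Electron. J. Probab. 21 (2016), no.~24.
\bibitem{AT2} A.~Auffinger and S.~Tang, \emph{On the time constant of high dimensional first passage percolation, revisited}, arXiv:2501.11589.
\bibitem{BG} J.~B\'erard and J.-B.~Gou\'er\'e, \emph{Brunet--Derrida behavior of branching-selection particle systems on the line}, Comm. Math. Phys. 298 (2010).
\bibitem{BS} R.~Boppana and J.~Spencer, \emph{A useful elementary correlation inequality}, J. Combin. Theory Ser. A 50 (1989).
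\bibitem{BD97} \'E.~Brunet and B.~Derrida, \emph{Shift in the velocity of a front due to a cutoff}, Phys. Rev. E 56 (1997).
\bibitem{BD04} \'E.~Brunet and B.~Derrida, \emph{Exactly soluble noisy traveling-wave equation appearing in the problem of directed polymers in a random medium}, Phys. Rev. E 70 (2004).
\bibitem{CoD} J.~Cook and B.~Derrida, \emph{Directed polymers in a random medium: $1/d$ expansion and the $n$-tree approximation}, J. Phys. A 23 (1990).
\bibitem{CEG} O.~Couronn\'e, N.~Enriquez and L.~Gerin, \emph{Construction of a short path in high-dimensional first passage percolation}, Electron. Commun. Probab. 16 (2011).
\bibitem{CD} J.~T.~Cox and R.~Durrett, \emph{Some limit theorems for percolation processes with necessary and sufficient conditions}, Ann. Probab. 9 (1981).
\bibitem{Dh86} D.~Dhar, \emph{Asymptotic shape of Eden clusters}, in On Growth and Form, Martinus Nijhoff, 1986.
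\bibitem{Dh88} D.~Dhar, \emph{First passage percolation in many dimensions}, Phys. Lett. A 130 (1988).
\bibitem{FP} J.~A.~Fill and R.~Pemantle, \emph{Percolation, first-passage percolation and covering times for Richardson's model on the $n$-cube}, Ann. Appl. Probab. 3 (1993).
\bibitem{Fre} D.~A.~Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. 3 (1975).
\bibitem{GHS} N.~Gantert, Y.~Hu and Z.~Shi, \emph{Asymptotics for the survival probability in a killed branching random walk}, Ann. Inst. H. Poincar\'e Probab. Statist. 47 (2011).
\bibitem{HS} T.~Hara and G.~Slade, \emph{The self-avoiding-walk and percolation critical points in high dimensions}, Combin. Probab. Comput. 4 (1995).
\bibitem{Har} T.~E.~Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Proc. Cambridge Philos. Soc. 56 (1960).
\bibitem{vdHS} R.~van der Hofstad and G.~Slade, \emph{Asymptotic expansions in $n^{-1}$ for percolation critical values on the $n$-cube and $\Z^n$}, Random Structures Algorithms 27 (2005).
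\bibitem{Kes} H.~Kesten, \emph{Aspects of first passage percolation}, Lecture Notes in Math. 1180, Springer, 1986.
\bibitem{Mar16} A.~Martinsson, \emph{Unoriented first-passage percolation on the $n$-cube}, Ann. Appl. Probab. 26 (2016).
\bibitem{Mar18} A.~Martinsson, \emph{First-passage percolation on Cartesian power graphs}, Ann. Probab. 46 (2018); arXiv:1506.08564.
\bibitem{MMQ} C.~Mueller, L.~Mytnik and J.~Quastel, \emph{Effect of noise on front propagation in reaction-diffusion equations of KPP type}, Invent. Math. 184 (2011).
\bibitem{PZ} G.~Parisi and Y.-C.~Zhang, \emph{Eden model in many dimensions}, Phys. Rev. Lett. 53 (1984).
\bibitem{Ric} D.~Richardson, \emph{Random growth in a tessellation}, Proc. Cambridge Philos. Soc. 74 (1973).
\bibitem{Shi} Z.~Shi, \emph{Branching Random Walks}, Lecture Notes in Math. 2151, Springer, 2015.
\end{thebibliography}}

\end{document}
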